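\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{oproblem}{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\bit}{\{0,1\}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Rb}{\overline{\mathrm{R}}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\xor}{\textnormal{\textsc{xor}}}
\newcommand{\Duel}{\textnormal{\textsc{Duel}}}
\DeclareMathOperator*{\E}{\mathrm{E}}

\title{All Error Tradeoffs of Total Functions and a Worst-Case\\ Strong Direct Sum for Randomized Query Complexity}
\author{Claude}
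\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We sharpen both theorems of Blais and Brody (2019) on randomized query complexity with small error.
\begin{description}
\item[Separation.] Computing a total Boolean function $f$ with error $3^{-\R(f)}$ takes as many queries in expectation, up to a constant factor, as computing it with no error. Hence $\Rb_0(f)=O(\R(f)^2)$, which removes the logarithm from the bound of Kulkarni and Tal and is tight. This fact and success amplification are the only constraints: we determine, up to constant factors, all the curves $\eps\mapsto\Rb_\eps(f)$ that total functions can have.
\item[Strong direct sum.] For every partial Boolean function $f$, every $k\ge1$ and every $0\le\eps\le\frac13$, the worst-case cost of computing $k$ instances of $f$, or their parity, with error $\eps$ is $\Theta(k)$ times the cost of computing one instance with error $\eps/k$ and abort probability $\eps^{1/k}/4$.
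\end{description}
In particular, some total function on $n$ bits satisfies $\Rb_\eps(f)=\Omega(\R(f)\log\frac1\eps)$ for all $\eps\ge2^{-\sqrt n}$ and $\R(f^k)=\Theta(k\log k\cdot\R(f))$ for all $2\le k\le2^{\sqrt n}$. Both ranges are optimal up to a constant factor in the exponent.
\end{abstract}

\section{Introduction}

This paper is about two questions studied by Blais and Brody~\cite{BB19}. The \emph{separation} problem asks how the randomized query complexity of a total function can depend on the error $\eps$. The \emph{direct sum} problem asks what it costs to solve $k$ instances of a function at once. We answer the first question for expected cost and the second for worst-case cost, in both cases up to constant factors and for all $0\le\eps\le\frac13$.

A randomized algorithm is a distribution on decision trees. It has \emph{error} $\eps$ for $f$ if, on each input in the domain of $f$, its output is wrong with probability at most $\eps$. Among such algorithms, $\R_\eps(f)$ is the least possible bound on the depth of the trees, and $\Rb_\eps(f)$ is the least possible bound on the expected number of queries on each input. We write $\R(f)=\R_{1/3}(f)$. Thus $\Rb_0(f)$ is the zero-error complexity and $\R_0(f)$ is the deterministic complexity $\D(f)$. Logarithms are to base $2$, and implied constants are absolute unless we say otherwise.

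If $N$ independent events each have probability at most $p\le\frac5{12}$, then
\begin{equation}\label{eq:tail}
\Pr[\text{at least half of them occur}]\le\big(4p(1-p)\big)^{N/2}\le p^{N/100}.
\end{equation}
Majority voting therefore gives \emph{success amplification}: for $\eps\le\frac13$ and $C\ge1$,
\begin{equation}\label{eq:amp}
\R_{\eps^C}(f)=O\big(C\cdot\R_\eps(f)\big)\qquad\text{and}\qquad\Rb_{\eps^C}(f)=O\big(C\cdot\Rb_\eps(f)\big).
\end{equation}
Together with Markov's inequality, this shows that $\R(f)=\Theta(\Rb_{1/3}(f))$.

\subsection{Our Results}

\paragraph*{Bounded-Error Separation Theorem}
Blais and Brody showed that amplification is sometimes optimal for total functions. They constructed $f:\bit^n\to\bit$ with $\Rb_\eps(f)=\Omega(\R(f)\log\frac1\eps)$ for $\eps>2^{-(n/\log n)^{1/3}}$. At the endpoint $\eps=0$, Ambainis et al.~\cite{ABB17} had found a total function with $\Rb_0(f)=\widetilde\Omega(\R(f)^2)$. Recently Ambainis, Iraids, and Kokainis~\cite{AIK26}, building on Pabbaraju~\cite{Pab26}, found a total function with $\R(f)=O(\sqrt n)$ and certificate complexity $\Omega(n)$, so that $\Rb_0(f)=\Omega(\R(f)^2)$. Ben-David and Kothari~\cite{BK26} independently obtained a nearly quadratic gap between the same two measures.

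In the other direction, Nisan~\cite{Nis91} proved $\D(f)=O(\R(f)^3)$ for total $f$. Midrij\=anis~\cite{Mid05} proved $\Rb_0(f)=O(\R(f)^2\log n)$, and Kulkarni and Tal~\cite{KT16} improved this to $O(\R(f)^2\log\R(f))$, the best previous bound that we know of. Our first result removes the logarithm. More precisely, it shows that for each total function the cost stops growing once the error reaches $3^{-\R(f)}$.

\begin{theorem}\label{thm:sat}
For every non-constant $f:\bit^n\to\bit$ and every $\eps\le3^{-\R(f)}$,
\[
\Rb_\eps(f)=\Theta\big(\Rb_0(f)\big).
\]
In particular, $\Rb_0(f)=O(\R(f)^2)$.
\end{theorem}

Totality is essential, since the partial gap identity function of~\cite{BB19} has $\R(f)=O(1)$ and $\Rb_\eps(f)=\Theta(\min\{\log\frac1\eps,n\})$.

We now have three constraints on the curve $t\mapsto\Rb_{3^{-t}}(f)$: monotonicity, amplification, and Theorem~\ref{thm:sat}. The main result says that there are no others.

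\begin{definition}
A function $\phi:[1,\infty)\to[1,\infty)$ is \emph{admissible} if $\phi(t)$ is nondecreasing, $\phi(t)/t$ is nonincreasing, and $\phi(t)$ is constant for $t\ge\phi(1)$. We write $\phi(\infty)$ for its final value.
\end{definition}

\begin{theorem}\label{thm:profile}
For every non-constant total Boolean function $f$ there is an admissible $\phi$ such that
\begin{equation}\label{eq:profile}
\Rb_{3^{-t}}(f)=\Theta\big(\phi(t)\big)\qquad\text{for all }1\le t\le\infty.
\end{equation}
Conversely, for every admissible $\phi$ there is a total Boolean function $f$ on at most $12\,\phi(\infty)$ bits that satisfies~\eqref{eq:profile}.
\end{theorem}

The number of bits in the second part is optimal up to a constant factor, because $\Rb_0(f)\le n$.

\paragraph*{Strong Direct Sum Theorem}
Let $f^k$ map $k$ inputs of $f$ to their $k$ values, and let $\xor_k\circ f$ map them to the parity of these values. Blais and Brody proved that $\Rb_\eps(f^k)=\Theta(k\cdot\Rb_{\eps/k}(f))$, strengthening the direct sum theorem of Jain, Klauck, and Santha~\cite{JKS10}. Brody et al.~\cite{BKLS23} extended this to $\xor_k\circ f$.

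Blais and Brody asked what happens for worst-case cost. The literal analogue $\R_\eps(f^k)=\Theta(k\cdot\R_{\eps/k}(f))$ is false~\cite{BGKW20,Sur24}. Suruga~\cite{Sur24,Sur26} studied the limit $k\to\infty$. Ben-David and Blais~\cite{BDB25} characterized the cost of success probability $\gamma^k$, but their upper bound assumes $k=\Omega((1-\gamma)^{-2})$, in which case $\gamma^k=e^{-\Omega(\sqrt k)}$. Belov, Erkhov, and Osinenko~\cite{BEO26} determine the best success probability under any query budget up to a factor polynomial in $k$. These results do not give the worst-case cost for general $k$ and small $\eps$.

To state the answer, let $\R_{\delta,\eps}(f)$ be the worst-case query complexity when, on each input, the algorithm may \emph{abort} with probability at most $\delta$ and give a wrong answer with probability at most $\eps$. This measure is an intermediate tool in~\cite{BB19}, where $\delta$ is a constant.

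\begin{theorem}\label{thm:ds}
For every partial or total Boolean function $f$, every $k\ge1$, and every $0\le\eps\le\frac13$, both $\R_\eps(f^k)$ and $\R_\eps(\xor_k\circ f)$ are
\[
\Theta\big(k\cdot\R_{p,\,\eps/k}(f)\big),\qquad\text{where }p=\tfrac14\eps^{1/k}.
\]
\end{theorem}

When $\eps\ge2^{-k}$ the bound is $\Theta(k\cdot\Rb_{\eps/k}(f))$, where the lower bounds are those of~\cite{BB19,BKLS23}. When $\eps=0$ it is $\Theta(k\cdot\D(f))$. The new part is the range in between, where the answer can be far from both $k\cdot\Rb_{\eps/k}(f)$ and $k\cdot\R_{\eps/k}(f)$; see the remark in Section~\ref{sec:ds-proof}.

\subsection{Applications}

\paragraph*{The Optimal Range of the Separation}
Theorem~\ref{thm:profile} gives the largest possible value of $\Rb_\eps(f)$ for every setting of the parameters.

\begin{corollary}\label{cor:extremal}
Let $1\le r\le n$. The maximum of $\Rb_\eps(f)$ over all $f:\bit^n\to\bit$ with $\R(f)\le r$ is
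\[
\Theta\big(\min\{n,\ r\log\tfrac1\eps,\ r^2\}\big),
\]
and a single function attains this bound for all $0\le\eps\le\frac13$. In particular, some total function has $\Rb_\eps(f)=\Omega(\R(f)\log\frac1\eps)$ for all $2^{-\sqrt n}\le\eps\le\frac13$, while every total function has $\Rb_0(f)=O(\sqrt n\cdot\R(f))$.
\end{corollary}

\paragraph*{Superlinear Direct Sums}
Answering a question of Drucker~\cite{Dru12}, Blais and Brody showed that $\R(f^k)=\Theta(k\log k\cdot\R(f))$ can hold for a total function when $k\le2^{(n/\log n)^{1/3}}$. We find where this behavior must end.

\begin{corollary}\label{cor:copies}
For every $n$, some $f:\bit^n\to\bit$ is non-constant and satisfies
\[
\R(f^k)=\Theta\big(k\log k\cdot\R(f)\big)\qquad\text{for all }2\le k\le2^{\sqrt n}.
\]
Every $f:\bit^n\to\bit$ satisfies $\R(f^k)=O(k\sqrt n\cdot\R(f))$ for all $k$, and $\R(f^k)=\Theta(k\cdot\Rb_0(f))$ for all $k\ge2^{\R(f)}$.
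\end{corollary}

\subsection{Proof Overviews}

\paragraph*{Bounded-Error Separation Theorem}
The arguments of~\cite{Mid05,KT16} repeat a bounded-error algorithm until its queries meet every minimal sensitive block of the input. Their logarithmic losses come from a union bound over blocks. We show that an input has only $2^{O(\R(f))}$ minimal sensitive blocks. The number of such blocks has been studied in terms of the sensitivity $s$, most recently by Chakraborty and G\'al~\cite{CG26}, but it can be as large as $s^s$, so sensitivity alone does not suffice. We use the algorithm itself to describe a block, by recording the times at which the coordinates of the block are first queried. This is in the spirit of the satisfiability coding lemma~\cite{PPZ99}.

For the converse part of Theorem~\ref{thm:profile}, we use a tournament among $a$ rows of $b$ bits each. It is a rectangular variant of the function of Pabbaraju~\cite{Pab26} as modified in~\cite{AIK26}. The shared random orders, and the algorithmic idea of keeping a champion whose density is tested during its matches, are from~\cite{AIK26}. Their function, combined with Theorem~\ref{thm:sat}, already gives the example for $r=\sqrt n$ in Corollary~\ref{cor:extremal}. To obtain all curves we need error $3^{-t}$ at expected cost $O(at+b)$, where the term $b$ is not multiplied by $t$. We achieve this by running two separate tournaments on random halves of the rows. The parity of several such functions then realizes any admissible curve.

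\paragraph*{Strong Direct Sum Theorem}
Following~\cite{BB19}, who adapted the idea from~\cite{MWY13}, we work with algorithms that abort. To each partially read instance we assign the optimal value of a game in which aborting costs $1$ and erring costs much more. The sum of these $k$ values is a submartingale, which controls the abort probability up to a constant. Their product is also a submartingale, which gives the $k$th root in Theorem~\ref{thm:ds}. Product potentials of a similar kind appear in the direct product theorems of~\cite{Dru12,BDB25,BEO26}.

\section{Bounded-Error Separation Theorem}

We prove Theorem~\ref{thm:sat} in Section~\ref{sec:blocks}. Sections~\ref{sec:duel}--\ref{sec:duel-ub} define and analyze the tournament function, and Section~\ref{sec:profile} proves Theorem~\ref{thm:profile}.

\subsection{Counting Minimal Sensitive Blocks}\label{sec:blocks}

Let $f:\bit^n\to\bit$, and let $x^B$ denote $x$ with the coordinates in $B$ flipped. The block $B$ is \emph{sensitive} at $x$ if $f(x^B)\ne f(x)$, and \emph{minimal} if in addition no proper subset of it is sensitive at $x$. The next claim is standard.

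\begin{claim}\label{clm:hit}
If $B$ is sensitive at $x$, then an $\eps$-error algorithm for $f$ queries a coordinate of $B$ on input $x$ with probability at least $1-2\eps$.
\end{claim}

\begin{proof}
A tree that avoids $B$ on input $x$ has the same output on $x$ and $x^B$, so it errs on one of them.
\end{proof}

\begin{lemma}\label{lem:count}
Let $f:\bit^n\to\bit$ and $r=\R(f)\ge1$. At every input $x$ there are at most $(3er)^b/b!$ minimal sensitive blocks of size $b$, and at most $2^{12r}$ in total.
\end{lemma}

\begin{proof}
Draw trees $T_1,T_2,\ldots$ independently from an $r$-query algorithm with error $\frac13$. Give the $u$th query of $T_j$ the \emph{time} $(j-1)r+u$.

Let $B$ be a minimal sensitive block at $x$, and run all the trees on $x^B$. For $i\in B$, let $\tau_B(i)$ be the first time at which coordinate $i$ is queried. By minimality, $f(x^{B\setminus\{i\}})=f(x)\ne f(x^B)$. So by Claim~\ref{clm:hit}, each tree queries $i$ on input $x^B$ with probability at least $\frac13$. Hence $\tau_B(i)$ is almost surely finite, and
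\begin{equation}\label{eq:time}
\E[\tau_B(i)]\le3r.
\end{equation}
Let $S_B=\{\tau_B(i):i\in B\}$. This is a set of $|B|$ distinct positive integers.

Given $x$ and the trees, the set $S_B$ determines $B$. To see this, simulate the trees in order, starting with no coordinate marked. When coordinate $i$ is queried, first mark it if the current time lies in $S_B$. Then answer $1-x_i$ if $i$ is marked and $x_i$ otherwise. By induction on time, this reproduces the runs on $x^B$, and the coordinates that get marked are exactly those of $B$.

Let $w_\tau=e^{-\tau/(3r)}$, so that $\sum_{\tau\ge1}w_\tau\le3r$. Let $\cB_b$ be the family of minimal sensitive blocks of size $b$ at $x$. The sets $S_B$ for $B\in\cB_b$ are distinct, so almost surely
\[
\sum_{B\in\cB_b}\ \prod_{\tau\in S_B}w_\tau\le\frac1{b!}\Big(\sum_{\tau\ge1}w_\tau\Big)^b\le\frac{(3r)^b}{b!}.
\]
By Jensen's inequality and~\eqref{eq:time}, each product on the left has expectation at least $e^{-b}$. Thus $|\cB_b|\le(3er)^b/b!$. Summing over $b$ gives at most $e^{3er}\le2^{12r}$ blocks.
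\end{proof}

The lemma is tight up to a factor $2^{O(b)}$. The \textsc{and} of $b$ disjoint \textsc{or}s, each of $r/b$ variables, has $(r/b)^b$ minimal sensitive blocks at the all-zero input.

\begin{proof}[Proof of Theorem~\ref{thm:sat}]
Let $r=\R(f)$ and $\eta=3^{-14r}\le2^{-12r-2}$, and let $\cA$ attain $\Rb_\eta(f)$. Fix $x$. By Claim~\ref{clm:hit} and Lemma~\ref{lem:count}, the queries of $\cA$ meet every minimal sensitive block at $x$ with probability at least $1-2\eta\cdot2^{12r}\ge\frac12$. In that case they meet every sensitive block, so $f$ is constant on the inputs consistent with the answers.

Repeat $\cA$ until the answers of a run determine $f$ in this sense, and output that value. This algorithm never errs, and by Wald's identity its expected cost is at most $2\Rb_\eta(f)$. By~\eqref{eq:amp},
\[
\Rb_0(f)\le2\Rb_\eta(f)=O\big(\Rb_{3^{-r}}(f)\big)=O(r^2).
\]
Finally, $\Rb_{3^{-r}}(f)\le\Rb_\eps(f)\le\Rb_0(f)$ for all $\eps\le3^{-r}$.
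\end{proof}

\subsection{Tournament Function}\label{sec:duel}

Fix integers $a,b\ge1$ and let $L=11(a+b)$. A string $z\in\bit^b$ is \emph{heavy} if its weight $|z|$ is at least $b/4$, and \emph{sparse} if $|z|<b/8$. Given permutations $P_1,\ldots,P_a$ of $[b]$, let $m_j(z)$ be the least $u$ such that bit $P_j(u)$ of $z$ is $1$, with $m_j(0^b)=\infty$. The following is a version of~\cite[Lemma~3.1]{AIK26}.

\begin{claim}\label{clm:orders}
There are permutations $P_1,\ldots,P_a$ such that $\sum_{j=1}^a m_j(z)\le L$ for every $z$ that is not sparse.
\end{claim}

\begin{proof}
Choose the permutations independently and uniformly. If $z$ is not sparse, then $\Pr[m_j(z)>u]\le(7/8)^u$. Comparison with a geometric variable of mean $8$ gives $\E[(16/15)^{m_j(z)}]\le2$. Since $(16/15)^{11}>2$, Markov's inequality yields
\[
\Pr\Big[\sum_jm_j(z)>L\Big]\le2^a(15/16)^L<2^{-b}.
\]
Now take a union bound over $z$.
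\end{proof}

Fix such permutations. An input $x$ consists of rows $x_1,\ldots,x_a\in\bit^b$. Row $i$ \emph{beats} row $j$ if $m_j(x_i)<m_i(x_j)$. A \emph{winner} is a heavy row that beats every other row. Define the total function
\[
\Duel_{a,b}(x)=1\iff x\text{ has a winner}.
\]

A \emph{match} between rows $i$ and $j$ proceeds in steps $u=1,\ldots,b$. Step $u$ reads bit $P_j(u)$ of row $i$ and bit $P_i(u)$ of row $j$, and the match ends after the first step that reads a $1$. The match decides whether $i$ beats $j$, and it lasts at most $m_j(x_i)$ steps.

\subsection{Lower Bound on the Query Complexity of Duel}

\begin{lemma}\label{lem:duel-lb}
For every $t\ge1$, $\Rb_{3^{-t}}(\Duel_{a,b})=\Omega(a\min\{t,b\})$.
\end{lemma}

\begin{proof}
By~\eqref{eq:amp}, it suffices to bound the expected cost $q$ of an algorithm with error $\eps=3^{-3t}$. For a tree drawn from the algorithm, let $Z_i$ be the set of positions that it reads in row $i$ on the all-zero input. Fix $i$ with $\E|Z_i|\le q/a$, and let $d=3q/a$. If $d>b/2$ we are done, so assume that $d\le b/2$.

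The all-zero input has no winner. So with probability at least $1-\eps-\frac13\ge\frac13$, the tree outputs $0$ on that input and has $|Z_i|\le d$. Fix such a tree. Let $y$ be uniformly random in row $i$ and zero elsewhere. With probability at least $2^{-d}$, row $i$ of $y$ vanishes on $Z_i$, and then the tree outputs $0$. Given this, the row still has at least $b/2$ uniform bits, so it is heavy with probability at least $\frac12$. If it is heavy then it is a winner, since all other rows are zero.

Averaging over the tree and $y$ gives $\eps\ge2^{-d}/6$. Hence $d\ge3t\log3-\log6\ge t$, and $q\ge at/3$.
\end{proof}

\subsection{Upper Bound on the Query Complexity of Duel}\label{sec:duel-ub}

\begin{lemma}\label{lem:duel-ub}
For every $t\ge1$, $\Rb_{3^{-t}}(\Duel_{a,b})=O(at+b)$.
\end{lemma}

\begin{proof}
Give each row a counter with initial value $h=\lceil11t\rceil$. To \emph{test} a row, read a uniformly random bit of it. Add $5$ to its counter if the bit is $1$, and subtract $1$ otherwise. The algorithm is as follows.
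\begin{enumerate}
\item Order the rows uniformly at random, and split the order into two lists of lengths $\lceil a/2\rceil$ and $\lfloor a/2\rfloor$.
\item Process each nonempty list separately. Its first row is the initial champion. For each later row $j$, play a match between the current champion $i$ and the challenger $j$, and test row $i$ once in each step. If the counter of $i$ reaches $0$, stop the match and make $j$ the champion. If the match ends and $i$ does not beat $j$, also make $j$ the champion.
\item For the final champion of each list, read its whole row. If the row is heavy, play its matches against all other rows, without tests. Output $1$ if this reveals a winner, and $0$ otherwise.
\end{enumerate}

For the analysis, draw in advance an infinite sequence of test positions for each row $i$. These define a random walk for its counter. Let $\sigma_i$ be the number of tests after which this walk first reaches $0$. If row $i$ is sparse, the increments have mean less than $-\frac14$, so $\E[\sigma_i]\le4h$ by optional stopping. If row $i$ is heavy, then $0.9$ raised to the value of the counter is a supermartingale, because $\frac14\cdot0.9^5+\frac34\cdot0.9^{-1}<1$. In that case $\Pr[\sigma_i<\infty]\le0.9^h\le3^{-t}$.

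The algorithm outputs $1$ only after verifying a winner. Suppose that $w$ is a winner. No row beats $w$, so $w$ becomes champion when its turn comes. If $\sigma_w=\infty$, it remains champion and is verified in Step~3. So the error is at most $3^{-t}$.

We now bound the cost on an arbitrary input. Each step of a match in Step~2 makes three queries. A sparse row $i$ is champion for at most $\sigma_i$ steps, so sparse champions account for at most $4ha$ steps in expectation.

For the other champions, consider one list. On its own, it is a uniformly random sequence of at most $\lceil a/2\rceil$ distinct rows, and its processing does not depend on the other list. Before a match, condition on the test positions and on the rows of this list processed so far. There are at most $a/2$ such rows. The conditioning fixes the champion $i$, and leaves the challenger uniform among at least $a/2$ rows. If $x_i$ is not sparse, then by Claim~\ref{clm:orders} the expected length of the match is at most $2L/a$. The list has at most $a/2$ matches, so such champions account for at most $L$ steps in expectation.

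Step~3 makes at most $2(b+2L)$ queries, again by Claim~\ref{clm:orders}. The expected total is $O(ha+L)=O(at+b)$.
\end{proof}

\subsection{Completing the Proof of Theorem~\ref{thm:profile}}\label{sec:profile}

\begin{proof}[Proof of the first part]
Let $r=\R(f)$ and $g(t)=\max\{r,\Rb_{3^{-t}}(f)\}$. Then $g$ is nondecreasing, $g(1)=r$, and $g(t)=\Theta(\Rb_{3^{-t}}(f))$. Define
\[
\phi(t)=t\cdot\inf_{1\le s\le t}\frac{g(s)}s\quad\text{for }1\le t\le r,
\qquad\phi(t)=\phi(r)\quad\text{for }t>r.
\]
Clearly $\phi(1)=r$ and $\phi(t)/t$ is nonincreasing. To check that $\phi$ is nondecreasing, let $t\le t'\le r$ and $1\le s\le t'$. If $s\le t$, then $t'g(s)/s\ge tg(s)/s\ge\phi(t)$. If $s>t$, then $t'g(s)/s\ge g(t)\ge\phi(t)$. So $\phi$ is admissible.

For $t\le r$ we have $\phi(t)\le g(t)$, and $\phi(t)=\Omega(g(t))$ by~\eqref{eq:amp}. For $t>r$, the bound~\eqref{eq:profile} follows from the case $t=r$ and Theorem~\ref{thm:sat}.
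\end{proof}

\begin{proof}[Proof of the second part]
Let $\phi$ be admissible, $r=\phi(1)$, and $\alpha(t)=\phi(t)/t$. The function $\phi$ is continuous, since $\phi(s)\le\phi(t)\le\frac ts\phi(s)$ for $s\le t$. We discretize it in a way that is standard in interpolation theory~\cite{BrK91}.

Set $t_0=1$. While $t_j<r$, let $t_{j+1}$ be the least $s\in[t_j,r]$ such that
\begin{equation}\label{eq:grid}
\phi(s)\ge2\phi(t_j)\qquad\text{and}\qquad\alpha(s)\le\tfrac12\alpha(t_j),
\end{equation}
or let $t_{j+1}=r$ if there is no such $s$. Every step except possibly the last satisfies~\eqref{eq:grid}, and so multiplies $t_j$ by at least $4$. The process therefore ends at some $t_J=r$. Summing geometric series gives, for $0\le l\le J$ and $1\le i\le J-l$,
\begin{equation}\label{eq:sums}
\sum_{j\le l}\phi(t_j)\le3\phi(t_l),\qquad\sum_{j\le J}t_j\le3r,\qquad\alpha(t_{l+i})\le2^{2-i}\alpha(t_{l+1}).
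\end{equation}

We claim that
\begin{equation}\label{eq:envelope}
\phi(t)\le2\max_j\ \alpha(t_j)\min\{t,t_j\}\qquad\text{for all }t\ge1.
\end{equation}
For $t\ge r$, use $j=J$. Otherwise $t_j\le t\le t_{j+1}$ for some $j<J$. By continuity and the choice of $t_{j+1}$, the inequalities in~\eqref{eq:grid} cannot both be strict at $s=t_{j+1}$. If $\phi(t_{j+1})\le2\phi(t_j)$, then $\phi(t)\le2\alpha(t_j)t_j$. If $\alpha(t_{j+1})\ge\frac12\alpha(t_j)$, then $\phi(t)\le t\alpha(t_j)\le2\alpha(t_{j+1})t$. This proves the claim.

Let $a_j=\lceil\alpha(t_j)\rceil$ and $b_j=\lceil t_j\rceil$. Since $\phi(t_j)\ge r\ge t_j\ge1$, we have $a_j\le2\alpha(t_j)$ and $b_j\le2t_j$. Define
\[
f=\Duel_{a_0,b_0}\oplus\cdots\oplus\Duel_{a_J,b_J}
\]
on disjoint sets of variables. By~\eqref{eq:sums}, the components $0,\ldots,l$ have at most $12\phi(t_l)$ variables in total. In particular, $f$ has at most $12\phi(\infty)$ variables.

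Each component is a restriction of $f$. So Lemma~\ref{lem:duel-lb} and~\eqref{eq:envelope} give $\Rb_{3^{-t}}(f)=\Omega(\phi(t))$, and the case $t=\infty$ follows by monotonicity.

For the upper bound, let $l$ be the largest index with $t_l\le t$. Read the components $0,\ldots,l$ in full, using at most $12\phi(t)$ queries. If $l=J$ we are done. Otherwise, compute component $l+i$ with error $3^{-(t+i)}$ for each $1\le i\le J-l$. The total error is at most $3^{-t}$. By Lemma~\ref{lem:duel-ub} and~\eqref{eq:sums}, the expected cost of these computations is
\[
O\Big(\sum_{i=1}^{J-l}\big(a_{l+i}(t+i)+b_{l+i}\big)\Big)=O\big(\alpha(t_{l+1})\,t+r\big)=O(\phi(t)),
\]
since $\alpha(t_{l+1})\le\alpha(t)$ and $r\le\phi(t)$.
\end{proof}

\section{Strong Direct Sum Theorem}

We prove a version of Theorem~\ref{thm:ds} in which the algorithm for $k$ instances may also abort.

\begin{theorem}\label{thm:ds2}
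Let $f$ be a partial or total Boolean function, $k\ge1$, and $0\le\eps\le\delta\le\frac15$. Then both $\R_{\delta,\eps}(f^k)$ and $\R_{\delta,\eps}(\xor_k\circ f)$ are
\[
\Theta\big(k\cdot\R_{p,\,\eps/k}(f)\big),\qquad\text{where }p=\tfrac14\delta^{1/k}.
\]
\end{theorem}

Taking $\delta=\frac15$ recovers the expected-cost theorems of~\cite{BB19,BKLS23}, by Proposition~\ref{prop:abort} below. Taking $\delta=\eps$ leads to Theorem~\ref{thm:ds}.

\subsection{Algorithms That Can Abort}

Call a pair $(\delta,\eps)$ \emph{regular} if $\delta+\eps\le\frac5{12}$ and $\eps\le4\delta$. Part (ii) below is essentially the comparison between aborting and expected cost in~\cite{BB19}.

\begin{proposition}\label{prop:abort}
Let $h$ be a partial function with finite range, and let $(\delta,\eps)$ be regular.
\begin{enumerate}
\item[(i)] For every $C\ge1$, $\R_{\delta/C,\,(\eps/C)^2}(h)=O(\R_{\delta,\eps}(h))$, with a constant that depends only on $C$.
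\item[(ii)] If $\delta\ge\frac1{20}$, then $\R_{\delta,\eps}(h)=\Theta(\Rb_\eps(h))$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), run the algorithm $100N$ times. Output a value if more than half of the runs return it, and abort otherwise. By~\eqref{eq:tail}, the abort probability is at most $(\delta+\eps)^N\le5\delta(5/12)^{N-1}$, and the error is at most $\eps^N\le\eps^2(5/12)^{N-2}$. Take $N$ large enough in terms of $C$.

For (ii), Markov's inequality gives $\R_{\delta,\eps}(h)\le\Rb_\eps(h)/\delta$. Conversely, use (i) to lower the error to $\eps/2$, and then rerun the algorithm until it does not abort. The expected number of runs is at most $2$, and the error is at most $\eps$.
\end{proof}

\subsection{Strong Direct Sum for Distributional Complexity}

\begin{lemma}\label{lem:dist}
Let $0<\eps\le\delta\le\frac1{30}$, and let $\mu$ be a distribution on the domain of $f$. Suppose that a $q$-query randomized algorithm $\cA$ for $\xor_k\circ f$ has abort probability at most $\delta$ and error at most $\eps^2$ under $\mu^k$. Then some decision tree $T$ for $f$ of depth at most $10q/k$ satisfies
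\[
\Pr_\mu[T\text{ aborts}]+\frac k\eps\Pr_\mu[T\text{ errs}]\le\min\Big\{(4\delta)^{1/k},\ \frac15\Big\}.
\]
\end{lemma}

\begin{proof}
Let $d=10q/k$ and $\lambda=k/\eps$. Consider partial assignments $\rho$ to one instance that have positive probability under $\mu$. Write $|\rho|$ for the number of bits set, and $\mu_\rho$ for the conditional distribution. Call $\rho$ \emph{short} if $|\rho|\le d$, and \emph{long} otherwise.

For short $\rho$, let $V(\rho)$ be the minimum of $\Pr[\text{abort}]+\lambda\Pr[\text{error}]$ under $\mu_\rho$, over all trees of depth at most $d-|\rho|$. For long $\rho$, let $V(\rho)=1$. Our goal is to bound $V(\emptyset)$. Let $e(\rho)=\min_{c\in\bit}\Pr_{\mu_\rho}[f=c]$. The function $V$ has two properties.
\begin{enumerate}
\item[(a)] We have $0\le V(\rho)\le1$, and $V(\rho)\le\lambda e(\rho)$ if $\rho$ is short. Indeed, a tree may abort at once or output the likelier value.
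\item[(b)] If $\rho'$ is obtained from $\rho$ by revealing a given new coordinate of an input drawn from $\mu_\rho$, then $V(\rho)\le\E[V(\rho')]$. If $\rho'$ is short, this holds because a tree may start with that query. If $\rho'$ is long, it holds by (a).
\end{enumerate}

Fix a tree of $\cA$, which we may assume never repeats a query, and run it on an input drawn from $\mu^k$. At any node, let $\rho_1,\ldots,\rho_k$ be the bits read so far in the $k$ instances. Conditioned on reaching the node, the instances are independent with distributions $\mu_{\rho_i}$. A query changes just one $\rho_i$. So by (b), neither
\[
X=\frac1k\sum_{i=1}^kV(\rho_i)\qquad\text{nor}\qquad Y=\prod_{i=1}^kV(\rho_i)
\]
decreases in expectation. Evaluating them at the leaf, and averaging over the trees of $\cA$, we get
\begin{equation}\label{eq:submart}
V(\emptyset)\le\E[X]\qquad\text{and}\qquad V(\emptyset)^k\le\E[Y].
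\end{equation}

Consider a leaf that does not abort, and let $\eta$ be the probability of error conditioned on reaching it. We claim that at this leaf
\begin{equation}\label{eq:leaf}
X\le\frac1{10}+\frac{2\eta}\eps\qquad\text{and}\qquad Y\le\frac{3\eta}\eps.
\end{equation}
If $\eta>\frac14$, both right-hand sides exceed $1$ and there is nothing to prove. Suppose that $\eta\le\frac14$. By independence, the bias of the parity is the product of the individual biases, so
\[
1-2\eta\le\prod_i\big(1-2e(\rho_i)\big)\le\exp\Big(-2\sum_ie(\rho_i)\Big).
\]
Since $-\ln(1-u)\le2u$ for $0\le u\le\frac12$, this gives $\sum_ie(\rho_i)\le2\eta$. By (a), the values $V(\rho_i)$ of the short $\rho_i$ sum to at most $2k\eta/\eps$. At most $k/10$ of the $\rho_i$ are long, because $\sum_i|\rho_i|\le q$. The bound on $X$ follows. Also, some short $\rho_i$ has $V(\rho_i)\le\frac{2k\eta/\eps}{0.9k}\le3\eta/\eps$, and the other factors of $Y$ are at most $1$. This proves~\eqref{eq:leaf}.

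At aborting leaves we use $X,Y\le1$. These leaves have total probability at most $\delta$, and the other leaves contribute at most $\eps^2$ to the expectation of $\eta$. So~\eqref{eq:submart} and~\eqref{eq:leaf} give
\[
V(\emptyset)\le\delta+\tfrac1{10}+2\eps\le\tfrac15
\qquad\text{and}\qquad
V(\emptyset)^k\le\delta+3\eps\le4\delta.\qedhere
\]
\end{proof}

\subsection{Proof of Theorems~\ref{thm:ds} and~\ref{thm:ds2}}\label{sec:ds-proof}

\begin{proof}[Proof of Theorem~\ref{thm:ds2}]
An algorithm for $f^k$ also computes $\xor_k\circ f$. So it suffices to prove the upper bound for the former and the lower bound for the latter.

\emph{Upper bound.} The pair $(p,\eps/k)$ is regular. By Proposition~\ref{prop:abort}(i), there is an algorithm for $f$ with $O(\R_{p,\eps/k}(f))$ queries, abort probability at most $p$, and error at most $\eps/(2k)$. Run it on the instances in order, starting again on the same instance whenever it aborts. Abort if $2k$ runs in total do not suffice. The probability that some run errs is at most $\eps$. The overall algorithm aborts only if at least $k$ of the $2k$ runs abort, which has probability at most $\binom{2k}kp^k\le\delta$.

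\emph{Lower bound.} By Proposition~\ref{prop:abort}(i), there is an algorithm for $\xor_k\circ f$ with $q=O(\R_{\delta,\eps}(\xor_k\circ f))$ queries, abort probability at most $\delta/6$, and error at most $(\eps/6)^2$. Let $v=\min\{\delta^{1/k},\frac15\}$. We claim that
\begin{equation}\label{eq:single}
\R_{v,\,\eps/k}(f)\le10q/k.
\end{equation}

Suppose first that $\eps>0$. Consider the finite zero-sum game in which one player chooses a tree of depth at most $10q/k$ and the other chooses an input of $f$. The first player pays $1$ for an abort and $6k/\eps$ for an error. By Lemma~\ref{lem:dist}, applied with $\delta/6$ and $\eps/6$, against every distribution on inputs some tree pays at most $v$ on average. By the minimax theorem, some distribution on trees pays at most $v$ on every input. It aborts with probability at most $v$ and errs with probability at most $\eps/k$, which proves~\eqref{eq:single}.

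If $\eps=0$, the same $q$-query algorithm also meets the requirements for the parameters $(\max\{\delta,\eps'\},\eps')$, for every small $\eps'>0$. Apply the previous paragraph and let $\eps'\to0$. The set of distributions on trees of depth at most $10q/k$ is compact, so~\eqref{eq:single} holds in the limit.

Finally, $\eps/k\le v\le\frac15$, so the pair $(v,\eps/k)$ is regular. Since $v/4\le p$, Proposition~\ref{prop:abort}(i) and~\eqref{eq:single} give $\R_{p,\eps/k}(f)=O(q/k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
Let $h$ be $f^k$ or $\xor_k\circ f$. Replacing an abort by an arbitrary answer and using~\eqref{eq:amp}, we have
\[
\R_\eps(h)\le\R_{\eps/2,\,\eps/2}(h)\le\R_{\eps^2}(h)=O(\R_\eps(h)).
\]
Theorem~\ref{thm:ds2} then gives $\R_\eps(h)=\Theta(k\cdot\R_{p',\,\eps/(2k)}(f))$, where $p'=\frac14(\eps/2)^{1/k}$. With $p=\frac14\eps^{1/k}$, we have $p/2\le p'\le p$. The pair $(p,\eps/k)$ is regular for all $\eps\le\frac13$ and $k\ge1$. So Proposition~\ref{prop:abort}(i) gives $\R_{p',\,\eps/(2k)}(f)=\Theta(\R_{p,\,\eps/k}(f))$.
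\end{proof}

\begin{remark}
Consider the following example from~\cite{BGKW20}. The input is a pair of $m$-bit strings, one zero and the other of weight $m/2$, and $f$ tells which one is zero. A random query finds a $1$ with probability $\frac14$. On the other hand, under either answer, $q\le m/4$ queries to a random input see only zeros with probability at least $3^{-q}$. Hence $\Rb_0(f)=O(1)$, and $\R_{\delta,\eps}(f)=\Theta(\min\{m,\log\frac1\delta\})$ for regular pairs. For $m=2k^2$ and $\eps=2^{-k^2}$ with $k\ge2$, Theorem~\ref{thm:ds} gives $\R_\eps(f^k)=\Theta(k^2)$. In comparison, $k\cdot\Rb_{\eps/k}(f)=\Theta(k)$ and $k\cdot\R_{\eps/k}(f)=\Theta(k^3)$.
\end{remark}

\subsection{Proof of Corollaries~\ref{cor:extremal} and~\ref{cor:copies}}

\begin{proof}[Proof of Corollary~\ref{cor:extremal}]
The three upper bounds come from reading the whole input, from~\eqref{eq:amp}, and from Theorem~\ref{thm:sat}.

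For the lower bound, let $c>0$ be a small absolute constant. If $cr<1$, take $f(x)=x_1$. Otherwise
\[
\phi(t)=\min\{cn,\ crt,\ (cr)^2\}
\]
is admissible and has $\phi(1)=cr$. The function given by Theorem~\ref{thm:profile} has at most $12cn$ variables and has $\R(f)=O(cr)$. For small enough $c$, these are at most $n$ and $r$ respectively. Pad the input with irrelevant variables.

The last sentence of the corollary follows by taking $r=\lceil\sqrt n\,\rceil$, and from the inequality $\min\{n,\R(f)^2\}\le\sqrt n\cdot\R(f)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:copies}]
At $\eps=\frac13$, Theorem~\ref{thm:ds} and Proposition~\ref{prop:abort}(ii) give
\[
\R(f^k)=\Theta\big(k\cdot\Rb_{1/(3k)}(f)\big),
\]
which also follows from~\cite{BB19}. The first two statements now follow from Corollary~\ref{cor:extremal} and~\eqref{eq:amp}. If $k\ge2^{\R(f)}$, then $(1/(3k))^2\le3^{-\R(f)}$. So~\eqref{eq:amp} and Theorem~\ref{thm:sat} give $\Rb_{1/(3k)}(f)=\Theta(\Rb_0(f))$.
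\end{proof}

\section{Conclusions and Open Problems}

Theorem~\ref{thm:profile} describes every way in which the expected query cost of a total function can depend on the error. We do not obtain such a description for worst-case cost. The bound of Corollary~\ref{cor:extremal} is also the maximum of $\R_\eps(f)$ when $\eps\ge2^{-r}$, by~\eqref{eq:amp}. For smaller $\eps$, however, $\R_\eps(f)$ can keep growing until it reaches $\D(f)$. The largest possible gap between $\D(f)$ and $\R(f)$ is unknown: there are total functions with $\D(f)=\Omega(\R(f)^2)$~\cite{AIK26}, and Kothari~\cite{Kot26} recently proved that $\D(f)=O(\R(f)^{2.943})$.

\begin{oproblem}
Which curves $\eps\mapsto\R_\eps(f)$ occur for total functions? In particular, does Theorem~\ref{thm:sat} hold with $\R$ in place of $\Rb$? This would imply $\D(f)=O(\R(f)^2)$.
\end{oproblem}

The only non-explicit part of our functions is the choice of permutations in Claim~\ref{clm:orders}.

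\begin{oproblem}
Construct explicit permutations that satisfy Claim~\ref{clm:orders} with $L=O(a+b)$.
\end{oproblem}

\end{document}
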